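\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Extremizability in arbitrary signature]{Extremizability of Fourier restriction to paraboloids of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that extremizers exist, and that normalized extremizing sequences are precompact modulo symmetries, for every valid, nonendpoint, scale-invariant Fourier extension inequality associated to a nondegenerate quadratic form on $\R^d$. The dimension and signature are arbitrary, and mixed norms are allowed. For $L^p\to L^q$ inequalities, boundedness need only be assumed for compactly supported data and off the scaling line, and the result is unconditional for $1<p<p_0$, with some $p_0>2$. In particular, hyperbolic paraboloids of every dimension obey scale-invariant estimates beyond the Stein--Tomas range.
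\end{abstract}

\maketitle

\section{Introduction}

For a long time, the search for functions attaining equality in Fourier restriction inequalities was confined to $L^2$. Stovall \cite{Stovall20} went further by showing that every valid, nonendpoint, scale-invariant $L^p\to L^q$ inequality for the elliptic paraboloid has extremizers, and that its extremizing sequences are precompact modulo symmetries. Bruce, Oliveira e Silva, and Stovall \cite{BOS} recently did the same for the saddle in $\R^3$. They pose the problem for higher dimensional hyperbolic paraboloids and point to a barrier: no scale-invariant estimate beyond the Stein--Tomas range was known for those surfaces \cite[Remark~1.3]{BOS}. In this article we prove such estimates and extend the theorems of \cite{BOS,Stovall20} to all dimensions, all signatures, and mixed norms.

We first fix notation and review what is known about boundedness. Let $J$ be a diagonal $d\times d$ matrix with entries $\pm1$, and set
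$$
Q(\xi,\eta):=\xi\cdot J\eta,\qquad Q(\xi):=Q(\xi,\xi),\qquad \Gamma(\xi):=(Q(\xi),\xi).
$$
Every nondegenerate real quadratic form has this shape in suitable coordinates. The restriction operator $\cR g:=\widehat g\circ\Gamma$ is the adjoint of the extension operator
$$
\cE f(t,x):=\int_{\R^d}e^{i(t,x)\cdot\Gamma(\xi)}f(\xi)\,d\xi.
$$
By scaling and by testing on a Gaussian, $\cE$ can map $L^p(\R^d)$ boundedly into $L^q(\R^{1+d})$ only if
$$
q=q(p):=\tfrac{d+2}d\,p'\qquad\text{and}\qquad p<\bar p:=\tfrac{2(d+1)}d.
$$
The second condition says that $p<q(p)$. The restriction conjecture asserts that these conditions suffice, and for $p\le2$ they do \cite{Strichartz}. For definite $Q$, the conjecture follows from the local smoothing theorem recently announced by OpenAI \cite{OpenAI} (see \cite[Section~1.1]{Wang}); we make no use of this. For indefinite $Q$ and $d=2$, it is known for $p<\frac{11}4$ by \cite{GLX,Stovall19}; see \cite{BOS} for the history and \cite{CraigStovall} for related work in $\R^3$. For indefinite $Q$ and $d\ge3$, the known improvements on Stein--Tomas \cite{Barron,HI,Li} concern compactly supported data and exponents off the scaling line.

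Let $O(Q)$ be the group of matrices $U$ with $U^TJU=J$. It is closed under transposition, and it is noncompact when $Q$ is indefinite. If $\xi_0\in\R^d$, $\rho>0$, $U\in O(Q)$, and $f^\sharp(\xi):=f(\xi_0+\rho U\xi)$, then
\begin{equation}\label{E:sym}
\cE f(t,x)=\rho^de^{i(t,x)\cdot\Gamma(\xi_0)}\,\cE f^\sharp\bigl(\rho^2t,\rho U^T(x+2tJ\xi_0)\bigr).
\end{equation}
Also, $\cE(e^{iz_0\cdot\Gamma}f)=\cE f(\cdot+z_0)$ for $z_0\in\R^{1+d}$. We write $\cS_p$ for the group of isometries of $L^p$ generated by the maps $f\mapsto\rho^{d/p}f^\sharp$ and the modulations $f\mapsto e^{iz_0\cdot\Gamma}f$, and we call its elements \emph{symmetries}. For each $S\in\cS_p$ there is an invertible isometry $T$ of $L^{q(p)}$ with $\cE S=T\cE$.

Given a bounded operator of norm $A$, an \emph{extremizer} is a nonzero $f$ whose image has norm $A\|f\|$. A \emph{normalized extremizing sequence} is a sequence of unit vectors whose images have norms tending to $A$. Let $\tau_0:=[-\frac12,\frac12]^d$.

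\begin{theorem}\label{T:main}
Let $d\ge1$, and let $Q$ have any signature. Suppose that $1<p_0\le\bar p$ and that
\begin{equation}\label{E:local}
\|\cE f\|_r\le C_r\|f\|_{p_0}\quad\text{for all $r>q(p_0)$ and all $f$ supported in $\tau_0$.}
\end{equation}
Let $1<p<p_0$. Then $\cE:L^p\to L^{q(p)}$ is bounded. Every normalized extremizing sequence has a subsequence $(f_n)$ for which there are $S_n\in\cS_p$ such that $S_nf_n$ converges in $L^p$ to an extremizer.

Moreover, \eqref{E:local} holds for some $p_0>2$ depending only on $d$.
\end{theorem}

Boundedness of $\cE:L^{p_0}\to L^{q(p_0)}$, which is the hypothesis in \cite{BOS,Stovall20}, implies \eqref{E:local}. The new cases are those with $Q$ indefinite and $d\ge3$. For them, to our knowledge, extremizers were not known to exist for any $p>1$, including $p=2$.

Let $p_*\in(2,\bar p]$ be the supremum of the $p_0$ for which \eqref{E:local} holds. For $p>p_*$ the operator is unbounded, so the theorem decides every $p>1$ except $p=p_*$. By interpolation with the $L^1\to L^\infty$ bound, \eqref{E:local} holds with $p_0=\bar p$ if $\cE:L^s(\tau_0)\to L^s$ is bounded for all $s>\bar p$. Thus \emph{extremizers exist in the whole range $1<p<\bar p$ if and only if the usual diagonal restriction conjecture holds for $Q$}, and in that case no exponent is left undecided. We do not prove that conjecture. Our lower bound for $p_*-2$ is effective but small, and if $p_*<\bar p$ we say nothing about $p=p_*$.

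The compactness argument also applies to mixed norms. Given $1\le a,b\le\infty$, define $p$ by
\begin{equation}\label{E:scaling}
\tfrac d{p'}=\tfrac2a+\tfrac db.
\end{equation}
Let $\cT\subseteq[0,1]^2$ be the set of points $(\frac1a,\frac1b)$ for which $1\le p<\infty$ and $\cE:L^p\to L^a_tL^b_x$ is bounded. This set is convex by complex interpolation. By \eqref{E:sym}, the maps $T$ above are also isometries of $L^a_tL^b_x$.

\begin{theorem}\label{T:mixed}
Let $(\frac1a,\frac1b)$ be an interior point of $\cT$. Then every normalized extremizing sequence for $\cE:L^p\to L^a_tL^b_x$ has a subsequence that, modulo $\cS_p$, converges in $L^p$ to an extremizer. This applies in particular to every Strichartz inequality, that is, to $p=2$, with $2<a<\infty$ and $b<\infty$.
\end{theorem}

For $p\ne2$ and $a\ne b$, this appears to be new even on the elliptic paraboloid. Duality yields the corresponding statement for restriction.

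\begin{corollary}\label{C:cor}
For the exponents of either theorem (with $a=b=q(p)$ in Theorem~\ref{T:main}), every normalized extremizing sequence for $\cR:L^{a'}_tL^{b'}_x\to L^{p'}$ has a subsequence that, modulo the dual symmetries, converges in norm to an extremizer.
\end{corollary}

When $p=2$, the existence of extremizers is due to Shao \cite{Shao} for definite $Q$ and general $d$. For the saddle in $\R^3$ it is contained in \cite{DMPS}, which builds on \cite{RV}. Gaussians are never extremal for $L^p\to L^{q(p)}$ with $p>1$, unless $Q$ is definite and $p=2$ \cite{COS,CQ}. Even then they can fail to be extremal for mixed norms \cite{GNO}.

We now describe the proof. One must first show that a function with a large extension concentrates on the image of $\tau_0$ under a symmetry. In \cite{BV,BOS,Stovall20} this comes from a Whitney decomposition and bilinear restriction estimates. For indefinite $Q$, the bilinear estimates require separation from the cone $\{Q=0\}$. When $d\ge3$ this cone contains a continuum of lines, and the boxes adapted to them overlap heavily.

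We avoid bilinear estimates altogether. In Section~\ref{S:inverse} we slice a level set of $\cE f$ in time and apply the $TT^*$ method. The pseudoconformal transformation then reduces matters to an $L^4$ estimate for the extension of a single slice. This strategy comes from the finite field work of Mockenhaupt--Tao \cite{MT} (see also \cite{Lewko}), and the use of the transformation goes back to Carbery \cite{Carbery}. The $L^4$ norm counts parallelograms whose sides are nearly $Q$-orthogonal, and Cramer's rule shows that a set containing many of them concentrates on a box of the required kind. The bounds are polynomial, which is what takes us past $p=2$.

In Section~\ref{S:line} we use these bounds to pass from \eqref{E:local} to the scaling line. Reducing to a few boxes and exploiting the orthogonality of distant ones is an idea from \cite{Stovall19}. We group the boxes into clusters in the spirit of Tao's $\eps$-removal lemma \cite{Tao99}, using the ball-growing device of \cite{AP}. Sections~\ref{S:freq} and~\ref{S:spacetime} follow the plan of \cite{Stovall20}, localizing first in frequency and then in space-time. The role of the exponent $\max\{p,p'\}$ was discovered there. We also use Lions's dichotomy argument \cite{Lions} and, as in \cite{KV,Stovall20}, local smoothing.

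\subsection*{Terminology}
A \emph{tile} is a set $\tau=\xi_0+\rho U\tau_0$ with $\xi_0\in\R^d$, $\rho>0$, and $U\in O(Q)$. Its measure is $\rho^d$, and it is a \emph{unit tile} if $\rho=1$. We write $M\tau$ for the concentric dilate of $\tau$ by $M$, and $\B$ for the closed unit ball of $\R^d$. For measurable $E\subseteq\R^d$, we set
$$
\kappa(E):=\sup\{|E\cap\tau|:\tau\text{ a unit tile}\}.
$$
We abbreviate $q_2:=q(2)$. In Section~\ref{S:inverse}, the constants $C$ and those implicit in $\lesssim$ depend only on $d$. Later they may also depend on the exponents and on the operator norms assumed finite, and further dependence is shown by subscripts.

\section{An inverse Strichartz theorem}\label{S:inverse}

The goal of this section is the following refinement of the Strichartz inequality $\|\cE f\|_{q_2}\lesssim\|f\|_2$.

\begin{proposition}\label{P:inverse}
There is $\theta=\theta(d)>0$ such that, whenever $\|f\|_2\le1$ and $\lambda>0$,
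\begin{equation}\label{E:inverse}
\lambda^{q_2}|\{|\cE f|>\lambda\}|\lesssim\sup_{\text{tiles }\tau,\ |\tau|=\lambda^2}\bigl(\lambda^{-1}\|\cE(f\chi_\tau)\|_\infty\bigr)^\theta.
\end{equation}
In particular, if $|f|\le\chi_E$, $|E|\le1$, and $0<\lambda\le1$, then
\begin{equation}\label{E:level}
|\{|\cE f|>\lambda\}|\lesssim\lambda^{-q_2}\min\{\lambda,\kappa(E)/\lambda\}^\theta\le\lambda^{-q_2}\kappa(E)^{\theta/2}.
\end{equation}
\end{proposition}

All of the geometry is contained in the next lemma.

\begin{lemma}\label{L:L4}
If $|v|\le\chi_E$ and $|E|<\infty$, then
$$
\int_{-1}^1\int_{\R^d}|\cE v|^4\,dx\,dt\lesssim|E|^{3-\frac1{d+1}}\kappa(E)^{\frac1{d+1}}.
$$
\end{lemma}

We also need two standard facts. The first is the local smoothing estimate \cite{CS,Sjolin,Vega}.

\begin{lemma}\label{L:standard}
\emph{(i)} For $x_0\in\R^d$ and $R>0$,
$$
\int_\R\int_{|x-x_0|\le R}|\cE f|^2\,dx\,dt\lesssim R\int|\xi|^{-1}|f(\xi)|^2\,d\xi.
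$$
\emph{(ii)} If $R\ge1\ge\eta>0$ and $|f|\le R\chi_{R\B}$, then $\{|\cE f|>\eta\}$ is covered by $O((R/\eta)^C)$ unit balls.
\end{lemma}

Finally, given $|E|<\infty$ and $\kappa_0>0$, we may repeatedly remove from $E$ its intersection with a unit tile, for as long as some such intersection has measure greater than $\kappa_0$. This yields a partition
\begin{equation}\label{E:greedy}
\begin{gathered}
E=E_*\cup E_1\cup\dots\cup E_N,\qquad \kappa(E_*)\le\kappa_0,\qquad N\le|E|/\kappa_0,\\
|E_j|>\kappa_0,\qquad E_j\subseteq\tau_j\ \text{ for some unit tile }\tau_j\quad(1\le j\le N).
\end{gathered}
\end{equation}

We deduce the proposition first and prove the lemmas afterwards.

\begin{proof}[Proof of Proposition~\ref{P:inverse}]
A tile of measure $\lambda^2\le1$ lies in a unit tile, and $\|\cE(f\chi_\tau)\|_\infty\le|E\cap\tau|$ when $|f|\le\chi_E$. So \eqref{E:level} follows from \eqref{E:inverse}.

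In proving \eqref{E:inverse}, we may dilate so that $\lambda=1$. Let $m:=|\{|\cE f|>1\}|$. Then $m\lesssim1$ by the Strichartz inequality, and we may assume that $m>0$. Put $K:=\max\{2,2/m\}$, and write $Y\lessapprox Z$ for $Y\le K^CZ$. Since $K\lesssim1/m$, it suffices to find a unit tile $\tau$ with $\|\cE(f\chi_\tau)\|_\infty\gtrapprox1$. This conclusion is unaffected by modulations and by the maps $f\mapsto f^\sharp$ with $\rho=1$.

\emph{Step 1: Choosing a time slice.}
Take a bounded Borel set $F\subseteq\{|\cE f|>1\}$ with $|F|=1/K$. By Plancherel, we may assume that all of its slices $F_t:=\{x:(t,x)\in F\}$ satisfy $|F_t|\lesssim1$. Let $g:=\chi_F\,\cE f/|\cE f|$ and $g_t:=g(t,\cdot)$. For $t\ne0$, define
$$
V_tv(x):=\cE\widehat v(t,x)=c_t|t|^{-d/2}\int e^{-iQ(x-y)/4t}v(y)\,dy,\qquad|c_t|=\pi^{d/2}.
$$
We have $|F|\le\langle\cE f,g\rangle\le\|\cR g\|_2$ and $\|\cR g\|_2^2=\iint\langle V_{t-s}g_s,g_t\rangle\,ds\,dt$. Hence
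$$
K^{-2}\le\iint I(s,t)\,ds\,dt,\qquad I(s,t):=\int_{F_t}|V_{t-s}g_s|\,dx.
$$
Plancherel and the formula for $V_t$ give
$$
I(s,t)\lesssim\min\{|F_s|+|F_t|,\ |t-s|^{-d/2}|F_s||F_t|\}.
$$
Let $\Lambda\ge1$. The region $|t-s|\le\Lambda^{-1}$ contributes $O(\Lambda^{-1})$ to the integral of $I$, and the region $|t-s|\ge\Lambda$ contributes $O(\Lambda^{-d/2})$. The part of the intermediate region where $|F_s|\le\Lambda^{-d-2}$ contributes $O(\Lambda^{d/2}\Lambda^{-d-2}\Lambda)=O(\Lambda^{-1})$. Fix $\Lambda=K^C$ so that these contributions total at most $K^{-2}/2$.

The remaining values of $s$ form a set of measure at most $\Lambda^{d+2}$. One of them therefore satisfies $\int_{\Lambda^{-1}<|t-s|<\Lambda}I(s,t)\,dt\gtrapprox1$. After modulating $f$, it is $s=0$, and we have
\begin{equation}\label{E:slice}
\int_{F'}|V_tg_0(x)|\,dx\,dt\gtrapprox1,\qquad F':=F\cap\{\Lambda^{-1}<|t|<\Lambda\}.
\end{equation}

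\emph{Step 2: Localizing the slice.}
Expanding $Q(x-y)$ gives
$$
|V_tv(x)|=\pi^{d/2}|t|^{-d/2}|\cE v(\Phi(t,x))|,\qquad\Phi(t,x):=\bigl(-\tfrac1{4t},\tfrac{Jx}{2t}\bigr).
$$
The map $\Phi$ is injective. On $F'$, both its Jacobian and $|t|^{-d/2}$ lie between $K^{-C}$ and $K^C$. Thus $|\Phi(F')|\lessapprox1$, and $\Phi(F')\subseteq\{|t|\le\Lambda\}$. By modulation, Lemma~\ref{L:L4} holds on every time interval of length $2$. Hence, if $|v|\le\chi_E$ and $|E|\lesssim1$, H\"older's inequality gives
$$
\int_{F'}|V_tv|\lessapprox\int_{\Phi(F')}|\cE v|\lessapprox\|\cE v\|_{L^4(\{|t|\le\Lambda\})}\lessapprox\kappa(E)^{\frac1{4(d+1)}}.
$$

Apply \eqref{E:greedy} to $F_0$, taking $\kappa_0=K^{-C}$ so small that $g_0\chi_{E_*}$ accounts for at most half of the integral in \eqref{E:slice}. As $N\lessapprox1$, some $w:=g_0\chi_{E_j}$ satisfies $\int_{F'}|V_tw|\gtrapprox1$. This function is supported in a unit tile $y_0+U\tau_0$. The substitution $x=y_0+Ux'$ commutes with $V_t$. By \eqref{E:sym}, its effect on $\cE f$ is that of applying to $f$ a modulation and an element of $O(Q)$. We may therefore assume that
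$$
|w|\le\chi_{\tau_0},\qquad\int_{\Phi(F')}|\cE w|\gtrapprox1.
$$

\emph{Step 3: Localizing $f$.}
Since $|\cE w|\le1$ and $|\Phi(F')|\lessapprox1$, there is $\eta\gtrapprox1$ such that $|\Phi(F')\cap\{|\cE w|>\eta\}|\gtrapprox1$. By Lemma~\ref{L:standard}(ii), $\Phi(F')$ meets some unit ball, centered at $(t_1,\zeta)$ say, in measure $\gtrapprox1$. The corresponding part of $F'$ has measure $\gtrapprox1$, and it lies in $\{|t|\le\Lambda,\ |x-2tJ\zeta|\le2\Lambda\}$. After a frequency translation of $f$, we may take $\zeta=0$. As $|\cE f|>1$ on $F'$,
$$
\|\cE f\|_{L^2(D)}\gtrapprox1,\qquad D:=\{|t|\le\Lambda,\ |x|\le2\Lambda\}.
$$
By Lemma~\ref{L:standard}(i), the part of $f$ outside $(2n+1)\tau_0$ contributes $O((\Lambda/n)^{1/2})$ to this norm. For a suitable integer $n\lessapprox1$, that is at most half of it. The cube $(2n+1)\tau_0$ consists of $(2n+1)^d$ unit tiles, so one of these, $\tau$, satisfies $\|\cE(f\chi_\tau)\|_{L^2(D)}\gtrapprox1$. Since $|D|\lessapprox1$, the proof is complete.
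\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:L4}]
By Plancherel,
$$
\int|\cE v(t,x)|^4dx=(2\pi)^d\iiint v(\xi)v(\xi+h+k)\overline{v(\xi+h)v(\xi+k)}\,e^{2itQ(h,k)}\,d\xi\,dh\,dk.
$$
We integrate this against $4(\sin t/t)^2$, which is at least $1$ on $[-1,1]$ and has Fourier transform supported in $[-2,2]$. This bounds the integral in the lemma by $C\int_E|\Omega^\xi|\,d\xi$, where
$$
\Omega^\xi:=\{(h,k):\xi+h,\ \xi+k,\ \xi+h+k\in E,\ |Q(h,k)|\le1\}.
$$
After translating $E$, it is enough to prove that $\Omega:=\Omega^0$ satisfies
\begin{equation}\label{E:Omega}
|\Omega|^{d+1}\lesssim|E|^{2d+1}\kappa(E).
\end{equation}

Let $W$ be the set of $(k,h_0,\dots,h_d)$ such that $(h_i,k)\in\Omega$ for all $i$. By H\"older's inequality, $|\Omega|^{d+1}\le|E|^d|W|$. Omitting one of the $h_i$ at a time produces $d+1$ determinants, all nonzero almost everywhere. Let $W'\subseteq W$ be the set where $|\det(h_1,\dots,h_d)|$ is nonzero and is the largest of their absolute values. By symmetry, $|W|\le(d+1)|W'|$.

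Fix linearly independent $h_1,\dots,h_d\in E$, and set
$$
P_1:=\Bigl\{\sum_{i=1}^dc_ih_i:|c_i|\le1\Bigr\},\qquad P_2:=\{k:|Q(h_i,k)|\le1,\ 1\le i\le d\}.
$$
If $(k,h_0,\dots,h_d)\in W'$, then $h_0\in P_1$ by Cramer's rule. Moreover, $k\in E\cap P_2$ and $\eta:=h_0+k\in E$. The set of such $(k,h_0)$ therefore has measure at most
$$
\int_E|E\cap P_2\cap(\eta-P_1)|\,d\eta.
$$
We claim that $P_2\cap(\eta-P_1)$ is covered by $O(1)$ unit tiles. Granting this, $|W'|\lesssim|E|^{d+1}\kappa(E)$, and \eqref{E:Omega} follows.

Any two points of $P_2\cap(\eta-P_1)$ differ by an element of $2P$, where $P:=P_1\cap P_2$. The set $P$ is a symmetric convex body, and $|Q(u,u')|\le d$ for $u,u'\in P$. By John's theorem, $L\B\subseteq P\subseteq\sqrt d\,L\B$ for some invertible matrix $L$. The symmetric matrix $L^TJL$ has norm at most $d$ and has the same signature as $J$. Hence $L^TJL=O^T\Delta J\Delta O$, with $O$ orthogonal and $\Delta$ diagonal with entries in $(0,\sqrt d\,]$. Then $U:=LO^T\Delta^{-1}$ belongs to $O(Q)$, and $L\B=U\Delta\B\subseteq\sqrt d\,U\B$. Thus $2P\subseteq2d\,U\B$, which proves the claim.
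\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:standard}]
For (i), split $f$ into $2d$ pieces, each supported where $\pm\xi_j\ge|\xi|/\sqrt d$ for one index $j$ and one sign. On such a set, replacing the coordinate $\xi_j$ by $Q(\xi)$ is an injective change of variables with Jacobian $2|\xi_j|$. For fixed $x_j$, Plancherel in the remaining $d$ space-time variables bounds the integral of $|\cE f|^2$ by $C\int|\xi_j|^{-1}|f|^2$. Now integrate in $x_j$.

For (ii), note that $\cE f$ is Lipschitz with constant $O(R^C)$. So $|\cE f|>\eta/2$ on a ball of radius $\gtrsim\eta R^{-C}$ about each point of $\{|\cE f|>\eta\}$. By the Strichartz inequality, a $1$-separated subset of $\{|\cE f|>\eta\}$ has $O((R/\eta)^C)$ points. A maximal such subset provides the centers.
\end{proof}

\section{Passage to the scaling line}\label{S:line}

Here we show that a local estimate implies a scale-invariant bound for level sets.

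\begin{proposition}\label{P:line}
Suppose that \eqref{E:local} holds for some $1<p_0\le\bar p$, and let $q>q(p_0)$. If $|f|\le\chi_E$ and $|E|\le1$, then $|\{|\cE f|>\lambda\}|\lesssim\lambda^{-q}$ for all $\lambda>0$.
\end{proposition}

The proof uses the fact that functions on dissimilar tiles have nearly disjoint extensions.

\begin{lemma}\label{L:distant}
Let $M\ge1\ge\eta>0$, and let $\tau,\tau'$ be unit tiles with $\tau'\not\subseteq M\tau$. If $|f|\le\chi_\tau$ and $|f'|\le\chi_{\tau'}$, then
$$
|\{|\cE f|>\eta\}\cap\{|\cE f'|>\eta\}|\le C\eta^{-C}M^{-1/2},
$$
with $C$ depending only on $d$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:line}]
Since $|\cE f|\le1$, we may assume that $\lambda<1$. Apply \eqref{E:greedy} with $\kappa_0:=\lambda^{C_1}$, where $C_1:=2q_2/\theta$. Write $f_*:=f\chi_{E_*}$ and $f_j:=f\chi_{E_j}$. By \eqref{E:level}, the set $Z_*:=\{|\cE f_*|>\lambda/2\}$ has measure $O(1)$. Put
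$$
\eta:=\lambda\kappa_0/4,\qquad F_j:=\{|\cE f_j|>\eta\},\qquad M:=\lambda^{-C_2},
$$
so that $N\eta\le\lambda/4$.

Form a graph on $\{1,\dots,N\}$ by joining $i$ and $j$ when $\tau_i\subseteq M\tau_j$ and $\tau_j\subseteq M\tau_i$. Let $Z$ be the union of $Z_*$ and the sets $F_i\cap F_j$ with $i,j$ distinct and not joined. By Lemma~\ref{L:distant}, $|Z|\lesssim1$ if $C_2=C_2(d)$ is large enough.

Let $\cN(i,n)$ be the ball of radius $n$ about $i$ in this graph. We claim that
\begin{equation}\label{E:nest}
\tau_j\subseteq M^n\tau_i\qquad\text{for }j\in\cN(i,n).
\end{equation}
By induction, it suffices to see that $\tau\subseteq M\tau'$ implies $M'\tau\subseteq M'M\tau'$ for $M'\ge1$. If $c,c'$ are the centers and $c\pm y\in\tau$, then
$$
c+M'y-c'=\tfrac{M'+1}2(c+y-c')-\tfrac{M'-1}2(c-y-c').
$$
This lies in $M'M(\tau'-c')$, since $\tau'-c'$ is convex and symmetric. The claim follows.

For a set $\cN$ of indices, let $\mu(\cN):=\sum_{j\in\cN}|E_j|$. This lies in $(\kappa_0,1]$ when $\cN$ is nonempty. Fix an integer $\ell\ge1$. For each $i$, the pigeonhole principle gives $n_i\in\{1,3,\dots,3^{\ell-1}\}$ with
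$$
\mu(\cN(i,3n_i))\le\kappa_0^{-1/\ell}\mu(\cN(i,n_i)).
$$
By the Vitali covering lemma, there is a set $I$ of indices such that the balls $\cN(i,n_i)$, $i\in I$, are disjoint, and every $\cN(j,n_j)$ is contained in $\cN(i,3n_i)$ for some $i\in I$. Let $g_i:=\sum_{j\in\cN(i,3n_i)}f_j$. Then
\begin{equation}\label{E:mass}
\|g_i\|_{p_0}\le1,\qquad\sum_{i\in I}\|g_i\|_{p_0}^{p_0}\le\kappa_0^{-1/\ell}.
\end{equation}

Suppose that $z\notin Z$ and $|\cE f(z)|>\lambda$. Since $N\eta\le\lambda/4$, the set $\{j:z\in F_j\}$ is nonempty. Any two of its elements are joined, so it lies in some $\cN(j,1)$, and hence in some $\cN(i,3n_i)$ with $i\in I$. Therefore
$$
|\cE g_i(z)|\ge|\cE f(z)|-|\cE f_*(z)|-N\eta>\lambda/4.
$$

Let $r>q_0:=q(p_0)$. By \eqref{E:nest}, $g_i$ is supported in the tile $M^{3^\ell}\tau_i$. So \eqref{E:sym} and \eqref{E:local} give
$$
\|\cE g_i\|_r^r\le C_r^r\,M^{3^\ell(d+2)(r/q_0-1)}\|g_i\|_{p_0}^r.
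$$
Since $r>q_0\ge p_0$, Chebyshev's inequality and \eqref{E:mass} yield
$$
|\{|\cE f|>\lambda\}|\lesssim_r1+\lambda^{-\beta},\qquad\beta:=r+\tfrac{C_1}\ell+C_23^\ell(d+2)\bigl(\tfrac r{q_0}-1\bigr).
$$
Choosing first $\ell$ large and then $r$ close to $q_0$ makes $\beta\le q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:distant}]
By \eqref{E:sym}, we may assume that $\tau=\tau_0$. Then $\{|\cE f|>\eta\}$ is covered by $O(\eta^{-C})$ unit balls. This settles the case $M<16$. For $M\ge16$, it suffices by Chebyshev's inequality to prove that $\int_B|\cE f'|^2\lesssim M^{-1/2}$ for every unit ball $B$.

Let $R:=M^{1/2}\le M/4$. The part of $f'$ outside $R\B$ obeys this bound by Lemma~\ref{L:standard}(i). The extension of the other part is bounded by $|\tau'\cap R\B|$. Now $\tau'$ contains a point of length greater than $M/2$. So if $\tau'$ meets $R\B$, it has an edge of length at least $M/4d$. The parallelepiped $\tau'$ is a union of translates of that edge, each meeting $R\B$ in length at most $2R$. Hence $|\tau'\cap R\B|\lesssim R/M=M^{-1/2}$, which suffices.
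\end{proof}

\section{Frequency localization}\label{S:freq}

In this section and the next, $(\frac1a,\frac1b)$ is an interior point of $\cT$, and $p$ is given by \eqref{E:scaling}. Thus $1<a,b,p<\infty$. We write
$$
X:=L^a_tL^b_x,\qquad A:=\|\cE\|_{L^p\to X},\qquad\gamma:=\min\{a,b\},\qquad\tilde p:=\max\{p,p'\}.
$$
If functions $u_j$ have disjoint supports, the triangle inequality in $L^{a/\gamma}_tL^{b/\gamma}_x$ gives
\begin{equation}\label{E:disjoint}
\Bigl\|\sum_ju_j\Bigr\|_X^\gamma\le\sum_j\|u_j\|_X^\gamma.
\end{equation}
For $R\ge1$, let $f^R:=f\chi_{\{|\xi|\le R,\ |f|\le R\}}$.

\begin{proposition}\label{P:freq}
Let $(f_n)$ be a normalized extremizing sequence for $\cE:L^p\to X$. After passing to a subsequence and applying a symmetry to each term,
\begin{equation}\label{E:tight}
\lim_{R\to\infty}\limsup_{n\to\infty}\|f_n-f_n^R\|_p=0.
\end{equation}
\end{proposition}

We need three lemmas, which are proved at the end of the section.

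\begin{lemma}\label{L:refined}
For some $\nu>0$ and all $f\in L^p$,
$$
\|\cE f\|_X\lesssim\|f\|_p^{1-\nu}\Bigl(\sup_{\text{tiles }\tau}|\tau|^{-1/p'}\int_\tau|f|\Bigr)^\nu.
$$
\end{lemma}

\begin{lemma}\label{L:balls}
Given $R\ge1$ and $\eps>0$, there is $N$ with the following property. If $|f|\le R\chi_{R\B}$, then $\|\chi_{Z^c}\cE f\|_X\le\eps$ for some union $Z$ of $N$ unit balls.
\end{lemma}

\begin{lemma}\label{L:exponents}
We have $\gamma>\tilde p$ and $p<\bar p$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:freq}]
By Lemma~\ref{L:refined}, we may apply symmetries so that $\int_{\tau_0}|f_n|\gtrsim1$ for large $n$. Since $\int_{\{|f_n|>R\}}|f_n|\le R^{1-p}$, it follows that $\|f_n^R\|_p\gtrsim1$ for large $R$ and $n$. Passing to a subsequence, we may assume that $\|f_n^R\|_p^p\to\alpha_R$ for each $R\in\N$. The numbers $\alpha_R$ increase to some $\alpha\in(0,1]$, and we must show that $\alpha=1$. Choose $R_n\to\infty$ so slowly that $\|f_n^{R_n}\|_p^p\to\alpha$, and set $H_n:=f_n-f_n^{R_n}$. Then $\|H_n\|_p^p\to1-\alpha$.

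We claim that $\|\cE H_n\|_{L^2(B)}\to0$, uniformly over unit balls $B$. Fix $M\ge1$. The part of $H_n$ where $|H_n|>M$ has $L^1$ norm at most $M^{1-p}$, so its extension is bounded by $M^{1-p}$. Once $R_n\ge M$, the remaining part $h_n$ is supported in $\{|\xi|>R_n\}$. Also $\|h_n\|_{\bar p}\lesssim_M1$, because $p<\bar p$. By Lemma~\ref{L:standard}(i), applied to truncations of $h_n$, and H\"older's inequality,
$$
\|\cE h_n\|_{L^2(B)}^2\lesssim\|h_n\|_{\bar p}^2\Bigl(\int_{|\xi|>R_n}|\xi|^{-d-1}\,d\xi\Bigr)^{\frac1{d+1}}\to0.
$$
Letting $M\to\infty$ proves the claim.

Fix $R\in\N$ and $\eps>0$, and let $Z_n$ be the union of $N$ unit balls that Lemma~\ref{L:balls} assigns to $f_n^R$. By the claim, there are $\eps_n\to0$ such that the sets $Y_n:=Z_n\cap\{|\cE H_n|\le\eps_n\}$ satisfy $|Z_n\setminus Y_n|\to0$. For functions supported in a unit ball, the $X$ norm is dominated by the $L^{\max\{a,b\}}$ norm. Since $|\cE f_n^R|\lesssim_R1$, both $\chi_{Y_n}\cE H_n$ and $\chi_{Z_n\setminus Y_n}\cE f_n^R$ therefore tend to zero in $X$. Thus
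$$
\cE f_n=\chi_{Y_n}\cE f_n^R+\chi_{Y_n^c}\cE H_n+\cE(f_n^{R_n}-f_n^R)+e_n,\qquad\limsup_{n\to\infty}\|e_n\|_X\le\eps.
$$
Applying \eqref{E:disjoint} to the first two terms and letting $n\to\infty$, we obtain
$$
A\le A\bigl(\alpha^{\gamma/p}+(1-\alpha)^{\gamma/p}\bigr)^{1/\gamma}+A(\alpha-\alpha_R)^{1/p}+\eps.
$$
Now let $\eps\to0$ and $R\to\infty$. Since $\gamma>p$ and $\alpha>0$, we conclude that $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:refined}]
Assume that $\|f\|_p=1$ and $\delta:=\|\cE f\|_X>0$. We first isolate one dyadic level of $f$; compare \cite[Section~3]{BOS}. Keeping $b$ fixed and varying $a$, we may apply the Marcinkiewicz theorem \cite[Theorem~V.3.15]{SW} to the sublinear operator $f\mapsto\|\cE f(t,\cdot)\|_b$. It shows that $\cE$ maps the Lorentz space $L^{p,a}$ boundedly into $X$. With $f_k:=f\chi_{\{2^k\le|f|<2^{k+1}\}}$, it follows that
$$
\Bigl\|\cE\sum_{k:\,\|f_k\|_p\le\eps}f_k\Bigr\|_X\lesssim\Bigl(\sum_{k:\,\|f_k\|_p\le\eps}\|f_k\|_p^a\Bigr)^{1/a}\le\eps^{1-p/a}.
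$$
Here $a>p$ by Lemma~\ref{L:exponents}. Taking $\eps$ to be a small multiple of $\delta^{a/(a-p)}$ makes the left side at most $\delta/2$. There are at most $\eps^{-p}$ other levels, so one of them satisfies $\|\cE f_k\|_X\gtrsim\delta^C$.

Both sides of the desired inequality are dilation invariant. We may therefore assume that the set $E$ carrying this level has measure $1$. Then $\sigma\le|f|<2\sigma$ on $E$ for some $\sigma$ with $\delta^C\lesssim\sigma\le1$. The function $h:=f\chi_E/2\sigma$ satisfies $|h|\le\chi_E$ and $\|\cE h\|_X\gtrsim\delta^C$.

Being interior, $(\frac1a,\frac1b)$ is a convex combination of $(\frac1{q_2},\frac1{q_2})$, with some weight $\vartheta>0$, and another point of $\cT$. All Lebesgue norms of $h$ are at most $1$, so H\"older's inequality gives $\|\cE h\|_X\lesssim\|\cE h\|_{q_2}^\vartheta$. By \eqref{E:level},
$$
\|\cE h\|_{q_2}^{q_2}\lesssim\int_0^1\min\{\lambda,\kappa(E)/\lambda\}^\theta\,\frac{d\lambda}\lambda\lesssim\kappa(E)^{\theta/2}.
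$$
Hence $\kappa(E)\gtrsim\delta^C$, and some unit tile satisfies $\int_\tau|f|\ge\sigma|E\cap\tau|\gtrsim\delta^C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:balls}]
Choose $\vartheta<1$ with $(\frac1{\vartheta a},\frac1{\vartheta b})\in\cT$. Then
$$
\|\chi_{\{|\cE f|\le\eta\}}\cE f\|_X\le\eta^{1-\vartheta}\|\cE f\|_{L^{\vartheta a}_tL^{\vartheta b}_x}^\vartheta\lesssim_R\eta^{1-\vartheta}.
$$
Take $\eta$ small and apply Lemma~\ref{L:standard}(ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:exponents}]
Each of the inequalities $a\ge p$, $b\ge p$, $a\ge p'$, $b\ge p'$ describes a closed half-plane in the variables $(\frac1a,\frac1b)$. If they hold throughout the interior of $\cT$, they therefore hold strictly there. The last one follows from \eqref{E:scaling}.

For the others, fix $0\ne\phi\in C_c^\infty(\tau_0)$, and consider first
$$
f(\xi)=\sum_{j=1}^Ne^{ijMz_0\cdot\Gamma(\xi)}\phi(\xi-2je_1),\qquad\|f\|_p=N^{1/p}\|\phi\|_p.
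$$
As $M\to\infty$, the extensions of the summands separate. Frequency translations do not change $\|\cE\phi(t,\cdot)\|_b$. Thus $\|\cE f\|_X$ tends to $N^{1/a}\|\cE\phi\|_X$ if $z_0=(1,0)$, and to $N^{1/b}\|\cE\phi\|_X$ if $z_0=(0,e_1)$. As $N$ is arbitrary, $a,b\ge p$.

Next let $f=\phi\sum_{j=1}^Ne^{ijMQ}$. Again $\|\cE f\|_X\to N^{1/a}\|\cE\phi\|_X$ as $M\to\infty$. Since $MQ$ equidistributes modulo $2\pi$,
$$
\|f\|_p^p\to\frac{\|\phi\|_p^p}{2\pi}\int_0^{2\pi}\Bigl|\sum_{j=1}^Ne^{ijs}\Bigr|^p\,ds\lesssim_\phi N^{p-1}.
$$
So $a\ge p'$. Finally, $\frac d{p'}=\frac2a+\frac db<\frac{d+2}p$, which says that $p<\bar p$.
\end{proof}

\section{Space-time localization}\label{S:spacetime}

For a sequence satisfying \eqref{E:tight}, only the modulations can still destroy compactness. The next proposition accounts for them.

\begin{proposition}\label{P:profile}
Suppose that $\|f_n\|_p\le1$ and that \eqref{E:tight} holds. After passing to a subsequence, there are points $z_n^j\in\R^{1+d}$ and functions $\phi^j\in L^p$, with $j$ in a finite or countable set, such that
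\begin{itemize}
\item[(i)] $|z_n^j-z_n^{j'}|\to\infty$ for $j\ne j'$;
\item[(ii)] $e^{iz_n^j\cdot\Gamma}f_n\rightharpoonup\phi^j$ weakly in $L^p$;
\item[(iii)] $\sum_j\|\phi^j\|_p^{\tilde p}\le1$;
\item[(iv)] $\limsup_n\|\cE f_n\|_X^\gamma\le\sum_j\|\cE\phi^j\|_X^\gamma$.
\end{itemize}
\end{proposition}

Conclusion (iii) is the Bessel-type inequality of \cite[Proposition~4.1]{Stovall20}. We give a direct proof.

\begin{lemma}\label{L:Bessel}
If $\|f_n\|_p\le1$, then \emph{(i)} and \emph{(ii)} imply \emph{(iii)}.
\end{lemma}

\begin{proof}
We may assume that there are finitely many indices $j$. Let $D\subseteq\R^d$ be a cube, and write $\langle\cdot\rangle_D$ for the average over $D$. The function $\cE\chi_D$ is uniformly continuous and lies in $L^{q_2}$, so it vanishes at infinity. By (i), the Gram matrix of the functions $e^{iz_n^j\cdot\Gamma}$ in $L^2(D,d\xi/|D|)$ therefore tends to the identity.

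Thus the map $h\mapsto(\langle e^{iz_n^j\cdot\Gamma}h\rangle_D)_j$ has norm $1+o(1)$ from $L^2(D,d\xi/|D|)$ to $\ell^2$. It has norm at most $1$ from $L^1(D,d\xi/|D|)$ to $\ell^\infty$. Its norm from $L^p(D,d\xi/|D|)$ to $\ell^{\tilde p}$ is then at most $1+o(1)$. For $p\le2$ this follows from the Riesz--Thorin theorem, and for $p\ge2$ from the inclusions $L^p\subseteq L^2$ and $\ell^2\subseteq\ell^p$. By (ii),
$$
|D|\Bigl(\sum_j|\langle\phi^j\rangle_D|^{\tilde p}\Bigr)^{p/\tilde p}\le\liminf_{n\to\infty}\int_D|f_n|^p.
$$
Sum over the dyadic cubes of side $2^{-m}$, and let $m\to\infty$. Fatou's lemma and the Lebesgue differentiation theorem give $\|(\sum_j|\phi^j|^{\tilde p})^{1/\tilde p}\|_p\le1$. Since $\tilde p\ge p$, Minkowski's inequality yields (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:profile}]
By \eqref{E:tight} and Lemma~\ref{L:balls}, for each $m\in\N$ there are sets $Z_n^m$, each a union of $N_m$ unit balls, such that
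$$
\limsup_{n\to\infty}\|\chi_{(Z_n^m)^c}\cE f_n\|_X\le1/m.
$$
The centers of these balls form countably many sequences indexed by $n$. By a diagonal argument, we may assume that the distance between any two of these sequences either stays bounded or tends to infinity. Call two sequences equivalent in the former case, and choose one sequence $(z_n^j)_n$ from each class. This gives (i). Another diagonal argument gives (ii), and Lemma~\ref{L:Bessel} gives (iii).

Next we show that $\chi_B\,\cE f_n(\cdot+z_n^j)\to\chi_B\,\cE\phi^j$ in $X$ for every ball $B$. If $f_n$ and $\phi^j$ are both multiplied by $\chi_{R\B}$, then (ii) gives bounded pointwise convergence, and hence convergence in $X$ on $B$. By \eqref{E:tight} and the boundedness of $\cE$, the error caused by this truncation is $o(1)$ as $n\to\infty$ and then $R\to\infty$.

For fixed $m$ and large $n$, the set $Z_n^m$ is contained in finitely many disjoint balls, centered at certain of the $z_n^j$, whose radius does not depend on $n$. By \eqref{E:disjoint} and the preceding paragraph,
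$$
\limsup_{n\to\infty}\|\cE f_n\|_X\le\Bigl(\sum_j\|\cE\phi^j\|_X^\gamma\Bigr)^{1/\gamma}+\frac1m.
$$
Letting $m\to\infty$ proves (iv).
\end{proof}

\section{Proofs of Theorems~\ref{T:main} and~\ref{T:mixed}}

We begin with the compactness assertion of Theorem~\ref{T:mixed}. Let $(f_n)$ be a normalized extremizing sequence. By Proposition~\ref{P:freq}, we may assume \eqref{E:tight}, so Proposition~\ref{P:profile} applies. Since $\gamma>\tilde p$,
$$
A^\gamma\le\sum_j\|\cE\phi^j\|_X^\gamma\le A^\gamma\sum_j\|\phi^j\|_p^\gamma\le A^\gamma\sum_j\|\phi^j\|_p^{\tilde p}\le A^\gamma.
$$
Equality holds throughout, which forces $\|\phi^j\|_p=1$ for one index $j$. For that index, the weak convergence $e^{iz_n^j\cdot\Gamma}f_n\rightharpoonup\phi^j$ is strong, by uniform convexity of $L^p$. By continuity, $\phi^j$ is an extremizer.

We turn to boundedness. Let $1<p_1<\bar p$, and suppose that
\begin{equation}\label{E:rwt}
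|\{|\cE f|>\lambda\}|\lesssim\lambda^{-q(p_1)}\qquad\text{whenever }\lambda>0,\ |f|\le\chi_E,\ |E|\le1.
\end{equation}
By dilation, $\cE$ is then of restricted weak type $(p_1,q(p_1))$. It also maps $L^1$ to $L^\infty$. Since $p<q(p)$, the Marcinkiewicz theorem shows that $\cE:L^p\to L^{q(p)}$ is bounded for $1<p<p_1$.

Under \eqref{E:local}, Proposition~\ref{P:line} gives \eqref{E:rwt} for every $1<p_1<p_0$. This proves the boundedness asserted in Theorem~\ref{T:main}. With no hypothesis, \eqref{E:level} gives \eqref{E:rwt} for every $p_1\in(2,\bar p)$ with $q(p_1)\ge q_2-\theta$. So $\cE:L^{p_0}\to L^{q(p_0)}$ is bounded for some $p_0=p_0(d)>2$. Since $\|\cE f\|_\infty\le\|f\|_{p_0}$ for $f$ supported in $\tau_0$, \eqref{E:local} holds for this $p_0$.

It remains to check that the relevant points are interior to $\cT$. This convex set contains the origin. It also contains the segment of points with $p=2$ and $a>2$, by the Strichartz estimates \cite{KT}; these rest only on the $L^2$ and dispersive bounds for $V_t$, which hold in every signature. The segment crosses the diagonal at $(\frac1{q_2},\frac1{q_2})$. We have just shown that $\cT$ contains a diagonal point on the far side of this segment from the origin. Hence every point of the segment with $2<a<\infty$ and $b<\infty$ is interior, which completes the proof of Theorem~\ref{T:mixed}.

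Finally, let $1<p<p_0$ be as in Theorem~\ref{T:main}. Then $\cT$ contains a diagonal point beyond $(\frac1{q(p)},\frac1{q(p)})$, as well as the origin and points on both sides of the diagonal. So $(\frac1{q(p)},\frac1{q(p)})$ is interior, and Theorem~\ref{T:mixed} supplies the remaining assertion of Theorem~\ref{T:main}. \qed

\section{Proof of the corollary: The restriction operator}

We argue as in \cite[Section~6]{Stovall20}. Let $(g_n)$ be a normalized extremizing sequence for $\cR:X^*\to L^{p'}$, where $X^*=L^{a'}_tL^{b'}_x$. Choose unit vectors $f_n\in L^p$ with $\langle\cE f_n,g_n\rangle=\|\cR g_n\|_{p'}\to A$. Then $(f_n)$ is extremizing for $\cE$, so along a subsequence $S_nf_n\to f$ in $L^p$ for some $S_n\in\cS_p$.

Write $\cE S_n=T_n\cE$, and apply the dual symmetries by setting $\tilde g_n:=(T_n^*)^{-1}g_n$. These are unit vectors, and $\langle\cE S_nf_n,\tilde g_n\rangle\to A$. Along a further subsequence, $\tilde g_n\rightharpoonup g$ weakly in $X^*$. Hence
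$$
A=\langle\cE f,g\rangle\le\|\cR g\|_{p'}\le A\|g\|_{X^*}\le A.
$$
Thus $g$ is an extremizer of norm $1$. Since $X^*$ is uniformly convex, $\tilde g_n\to g$ in norm. \qed

\end{document}
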